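\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
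\newcommand{\cX}{\mathcal{X}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[HMS for Coulomb branches]{Homological mirror symmetry for Coulomb branches with matter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth, possibly resolved, Coulomb branch of a three-dimensional gauge theory $(G,\bN)$, with the real part of its holomorphic symplectic form. We show that the partially wrapped Fukaya category of $X$ consists of the perfect modules over an explicit algebra, finite over $T\git W$. This algebra is the equivariant $K$-theory of a Steinberg-type variety of $\bN$. The result holds over $\bZ$, for every connected reductive $G$ and every $\bN$ for which $X$ is smooth. The case $\bN=0$ is Jin's theorem on universal centralizers.
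\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main results}

Let $G$ be a connected complex reductive group of rank $n$, with maximal torus and Borel subgroup $T\subset B$ and Weyl group $W$. Let $\bN$ be a representation of $G$. Braverman, Finkelberg and Nakajima \cite{BFN1} attach to $(G,\bN)$ its \emph{Coulomb branch} $\cM$. This is an affine Poisson variety of dimension $2n$. It carries an integrable system over $\fc=\ft\git W$ whose general fiber is the dual torus $T^\vee$. A \emph{mass}, meaning a $\bC^\times$-action on $\bN$ that commutes with $G$, gives a partial resolution $X\to\cM$, and hence an integrable system
\[
\pi:X\longrightarrow\fc .
\]
Many of the holomorphic symplectic manifolds of representation theory arise as smooth $X$ \cite{BFN1,BFN2,BFN3}. Among them are smooth hypertoric varieties, Hilbert schemes of points on resolved $A_k$ surfaces, resolved bow varieties, moduli spaces of $ADE$ monopoles, and the resolutions of generalized affine Grassmannian slices by minuscule convolution.

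For $\bN=0$, the Coulomb branch is the universal centralizer $J$ of the Langlands dual group $G^\vee$. Jin made $J$ into a Liouville sector and found its mirror. In the simplest case her result reads as follows.

\begin{thm}[\cite{Jin}]\label{thm:jin}
If $[G,G]$ is simply connected, then $\cW(J)\simeq\Coh(T\git W)$ over $\bC$.
\end{thm}

The problem of extending this to other Coulomb branches is posed in \cite[\S1.3]{Jin}. We solve it whenever $X$ is smooth.

We first describe the A-side. The homological grading gives a $\bC^\times$-action on $X$ that scales the holomorphic symplectic form $\Omega$ with weight one. So $\Omega=d\theta$ for a canonical form $\theta$.

\begin{prop}[cf. Proposition \ref{prop:sector}]
If $X$ is smooth, then $(X,\re\theta)$ is exhausted by a smooth family of Liouville sectors that are proper over $\fc$.
\end{prop}

We write $\cW(X)$ for their common wrapped Fukaya category \cite{GPS1}, over $\bZ$, closed under cones and summands. Its Lagrangians are proper over $\fc$. They are wrapped by Hamiltonians pulled back from $\fc$, so the wrapping stops at the ends of the zero fiber $\Lambda=\pi^{-1}(0)$.

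Next we describe the B-side. Let $(\chi_i,m_i)$ be the weights of $T\times\bC^\times$ on $\bN$, listed with multiplicity. We assume that all $m_i>0$, which loses no smooth $X$ (Remark \ref{rem:mass}). The zero sets of the affine functions
\[
\ell_i=\chi_i+m_i
\]
cut the open dominant cone in $\ft_\bR$ into finitely many \emph{chambers} $\sigma$. Let $\bN_\sigma\subset\bN$ be the sum of the weight spaces with $\ell_i|_\sigma>0$. It is $B$-stable, and we put $Y_\sigma=G\times^B\bN_\sigma$. Let a second copy of $\bC^\times$ dilate $\bN$, with representation ring $\bZ[q^{\pm1}]$. Convolution makes
\begin{equation}\label{eq:A}
A=\bigoplus_{\sigma,\sigma'}A(\sigma,\sigma'),\qquad
A(\sigma,\sigma')=K^{G\times\bC^\times}(Y_{\sigma'}\times_\bN Y_\sigma)\big|_{q=-1}
\end{equation}
into an algebra. Put $S=\bZ[X^*(T)]$. Then $A$ is finite over $R=S^W$, the coordinate ring of $T\git W$. If some central element of $G$ acts on $\bN$ by $-1$, one may replace \eqref{eq:A} by $G$-equivariant $K$-theory.

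\begin{thm}[cf. Theorem \ref{thm:main}]\label{thm:intro}
Assume that $X$ is smooth. There are Lagrangian discs $F_\sigma\subset X$, indexed by the chambers, that split-generate $\cW(X)$. Their wrapped Floer cohomology lies in degree zero and is isomorphic to $A$ as an algebra. Consequently
\[
\cW(X)\simeq\Perf(A).
\]
\end{thm}

Thus the Fukaya category of the Coulomb branch is computed by the $K$-theory of spaces over the stack $\bN/G$, whose cotangent stack is the Higgs branch. For quiver gauge theories, $A$ is a $K$-theoretic weighted Khovanov--Lauda--Rouquier algebra. For $\bN=0$ and $[G,G]$ simply connected, $A=\End_R(S)$ is Morita equivalent to $R$, and we recover Theorem \ref{thm:jin}.

\subsection{Examples in rank one and idea of proof}

\subsubsection{Examples}
Take $G=\bC^\times$ and $\bN=\bC^k$ with weight one and distinct masses. Then $X$ is the minimal resolution of $\{xy=\xi^k\}$, and there are $k+1$ chambers in a row. The algebra $A$ is the path algebra over $\bZ[t^{\pm1}]$ of the doubled linear quiver, modulo the relations $uv=vu=1+t$ for each pair $u,v$ of opposite arrows. For $k=1,2$ these are the familiar quivers of perverse sheaves on $(\bC,0)$ and on $(\mathbb P^1,0,\infty)$, with monodromy $-t$.

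Now take $G=SL_2$ and $\bN=\bC^2$. There are two chambers, and $A$ is Morita equivalent to its corner at the unbounded one. This corner is the algebra of operators on $\bZ[t^{\pm1}]$ generated by $t^{\pm1}$ and $(1-t)^{-1}(1-s)$, where $s(t)=t^{-1}$. It is also the algebra $A$ of the pair $(PGL_2,0)$. The two answers had to agree, since both theories have the universal centralizer of $SL_2$ as their Coulomb branch.

\subsubsection{Idea of proof of Theorem \ref{thm:intro}}
A general Coulomb branch is not given as a Whittaker reduction, so the Bruhat decomposition used in \cite{Jin} is unavailable. We replace it by a degeneration of $X$. The special fiber contains a copy of $T^*T^\vee$ for each chamber, and $F_\sigma$ is a cotangent fiber in this copy, moved to a nearby fiber of the degeneration.

To prove generation, we decompose any Lagrangian into linking discs of $\Lambda$. The disc $F_\sigma$ is holomorphic near $\Lambda$. Turning it through a half circle of the $\bC^\times$-action reverses the order of its decomposition, and this forces the decomposition to split. A dimension count shows that every linking disc occurs in some $F_\sigma$. No Weinstein structure is needed.

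To find the algebra, we show that the relevant Reeb chords avoid the discriminant of $\pi$, so that they are straight lines. Theories of rank one then supply a map from $A$ to the Floer algebra, and a comparison of determinants shows that it is bijective. The value $q=-1$ comes from the spin structure on a Lefschetz thimble.

\subsection{Related works and future directions}

The closest work is \cite{Jin}. We do not use its main theorem, but we take three ideas from it: wrapping by the integrable system, using a subsector $T^*T^\vee$, and testing against conormals of compact tori with local systems. Jin and Yun \cite{JY} glue the categories $\cW(J)$ to obtain mirror symmetry for affine Toda systems, again without matter.

For abelian $G$, closely related categories were computed by microlocal methods in \cite{GMW,CGH}. The link with three-dimensional mirror symmetry is discussed in \cite{GH}. For quivers, Aganagic, Danilenko, Li, Shende and Zhou \cite{ADLSZ} embed cylindrical KLRW categories into Fukaya--Seidel categories of \emph{multiplicative} Coulomb branches; see also \cite{Kre}. Their space, symplectic form and mirror all differ from ours. Hecke algebras also arise from Floer theory in \cite{HTY}.

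Webster \cite{Web1,Web2} showed that the Borel--Moore analogues of \eqref{eq:A} govern Gelfand--Tsetlin modules over quantized Coulomb branches. Theorem \ref{thm:intro} is a Betti counterpart of his results, and its chamber combinatorics is his. The decomposition into linking discs is the method of \cite{GPS2}. Our splitting argument is modeled on the splitting of Stokes filtrations over a half circle. Rotation of the phase of $\Omega$ is also used in \cite{SV}, and a related exactness property of microstalks is proved in \cite{CKNS}.

We do not treat singular $X$, or Fukaya categories twisted by a $B$-field. We expect the latter to produce the other values of the equivariant parameters.

\subsection{Organization}
Section \ref{sec:def} recalls the definition of $X$ and constructs the degeneration. Section \ref{sec:sector} gives the sector structure and proves generation. Section \ref{sec:wrap} contains the calculation of Reeb chords. In Section \ref{sec:hms} we deduce the main theorem from two propositions, on pure gauge theory and on a single matter field. These are proved in Section \ref{sec:props}.

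\section{Definition of $X$ and its degeneration}\label{sec:def}

\subsection{Definition of $X$}

Fix a rational $W$-invariant inner product on $\ft_\bR$, and use it to identify $\ft$ with $\mathrm{Lie}\,T^\vee$. The \emph{linear walls} are the kernels in $\ft$ of the roots and of the nonzero $\chi_i$. Let $\ft^\circ$ be their complement. Points of $\ft\times T^\vee=T^*T^\vee$ are written $(\xi,z)$.

For $\mu=(\lambda,k)\in X_*(T)\oplus\bZ$, put $\ell_i(\mu)=\chi_i(\lambda)+km_i$, $\alpha(\mu)=\alpha(\lambda)$ and $z^\mu=z^\lambda z_0^k$, where $z_0$ is an extra variable. Write $\nu\le\mu$ if $\mu-\nu$ is a sum of positive coroots. Define a rational function on $\ft$ by
\[
e_\mu=\prod_{\ell_i(\mu)<0}\chi_i^{-\ell_i(\mu)}\prod_{\alpha>0}\alpha^{-\alpha(\mu)} .
\]

By definition $\cM=\Spec\cA_0$ and $X=\Proj\cA$. Here $\cA=\cA(G,\bN)=\bigoplus_{k\ge0}\cA_k$, and $\cA_k$ is the $G[[t]]$-equivariant Borel--Moore homology of the part of the variety of triples of $(G\times\bC^\times,\bN)$ lying over the coweight $k$ of $\bC^\times$ \cite{BFN3}. We use $\cA$ only through its abelianization
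\[
\cA\subset\cA(G,0)\subset\bC[\ft^\circ\times T^\vee]^W[z_0].
\]
Write its elements as $\sum c_\nu(\xi)z^\nu$, and let $\cA_{\le\mu}$ consist of those whose exponents all satisfy $\nu\le\mu$. The following facts are taken from \cite[\S\S3--6]{BFN1}, applied to $G\times\bC^\times$ with the equivariant parameter of $\bC^\times$ set to zero.

\begin{itemize}
\item[(A1)] We have $\cA=\sum_\mu\cA_{\le\mu}$. For dominant $\mu$, the coefficient $c_\mu$ identifies $\cA_{\le\mu}/\sum_{\nu<\mu}\cA_{\le\nu}$ with $\bC[\ft]^{W_\mu}e_\mu$. For other $\mu$ this quotient is zero. The associated graded algebra is finitely generated.
\item[(A2)] Let $p\in\ft$ and $M=Z_G(p)$. Then $\bC[\ft]^{W_M}\otimes_{\bC[\fc]}\cA(G,\bN)$ and $\cA(M,\bN)$ agree after localization at $p$.
\item[(A3)] The algebra $\cA$ is graded by the degree in $\xi$. Both $\cM$ and $X$ are Poisson. On $(\ft^\circ\times T^\vee)/W$ the bracket is that of $\Omega=d\theta$, where $\theta=\langle\xi,d\log z\rangle$. Bracketing with $\bC[\fc]$ preserves each $\cA_{\le\mu}$.
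\item[(A4)] \cite{BFM} We have $\cA(G,0)=\bC[J][z_0]$, where $J$ is the universal centralizer of $G^\vee$. If $G$ has a single positive root $\alpha$, then $\bC[J]=\bC[\ft\times T^\vee][(z^{\alpha^\vee}-1)/\alpha]^W$.
\end{itemize}

From now on $X$ is smooth. Since $\cM$ has symplectic singularities \cite{Bel}, the form $\Omega$ is regular on $X$. It is inverse to the Poisson bivector, hence symplectic. Its contraction with the Euler field is $\theta$. By (A1), $\pi$ is flat. So $\Lambda=\pi^{-1}(0)$ is a flat limit of Lagrangian fibers, and is a conic Lagrangian subvariety. The Hamiltonian fields of $\bC[\fc]$ act linearly on the finite $\bC[\fc]$-modules $\cA_{\le\mu}$. Hence all Hamiltonians pulled back from $\fc$ have complete flows.

For fixed $\lambda$ and large $k$, all $\ell_i(\lambda,k)$ are positive. So by (A1), $J$ is the open subset $\{z_0\ne0\}$ of $X$. We write $\Sigma\subset J$ for the Kostant section $\{z=1\}$.

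\begin{remark}\label{rem:mass}
Every smooth flavor resolution, including a smooth $\cM$, comes from a positive mass. A multiple of any flavor cocharacter lifts to a mass $m$. Replace $m$ by $Km+1$ with $K\gg0$, so that no $m_i$ is zero. By variation of GIT, the new variety maps to the old one by a projective birational Poisson morphism. The locus over which this is not an isomorphism is preserved by all local Hamiltonian flows, so it is empty. Finally, replacing the summands of negative mass by their duals does not change the Coulomb branch of $G\times\bC^\times$ \cite[\S6]{BFN1}.
\end{remark}

\subsection{The degeneration and its charts}

We apply Vinberg's multi-Rees construction \cite{Vin} to the filtration in (A1). Let $g$ be a variable in a second copy of $T^\vee$, with $g^{(\lambda,k)}=g^\lambda$. Put
\[
\cB=\bigoplus_\mu g^{-\mu}\cA_{\le\mu},\qquad \zeta=g^{-1}z,\qquad\tau_j=g^{-\alpha_j^\vee},
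\]
where $\alpha_1,\dots,\alpha_r$ are the simple roots. An element of degree $\mu$ has the form $\sum c_\nu\,g^{\nu-\mu}\zeta^\nu$, and each $g^{\nu-\mu}$ is a monomial in $\tau$. By (A1), $\cB$ is finitely generated and is free over $\bC[\fc][\tau]$, with
\[
\cB/(\tau)=\bigoplus_{\mu\text{ dominant}}\bC[\ft]^{W_\mu}e_\mu\zeta^\mu .
\]
So $\cX=\Proj\cB$, taken with respect to $k$, is flat over $\fc\times\bC^r$. Each $g\in T^\vee$ identifies the fiber $\cX_{\tau(g)}$ with $X$, through $z=g\zeta$.

A facet of a chamber lies either in some $\{\ell_i=0\}$ or in the kernel of a simple root. We call it a \emph{matter facet} or a \emph{root facet}. It cannot be both, since $m_i>0$. For a chamber or facet $\sigma$, let $X_\sigma$ be the Coulomb branch of the theory formed by the roots $\alpha$ and the weights $(\chi_i,m_i)$ for which $\alpha$, respectively $\ell_i$, vanishes on $\sigma$. For a chamber this is $T^*T^\vee$. For a root facet it is the Coulomb branch of $(L,0)$, with $L$ a Levi subgroup of semisimple rank one. Put
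\begin{equation}\label{eq:twist}
\zeta_\sigma^\nu=\zeta^\nu\prod_{\ell_i|_\sigma<0}\chi_i^{-\ell_i(\nu)}\prod_{\alpha|_\sigma>0}\alpha^{-\alpha(\nu)} .
\end{equation}
If $v_\sigma$ is the sum of the linear forms $\chi_i$ and $\alpha$ in these two products, then
\begin{equation}\label{eq:theta}
\theta=\langle\xi,d\log\zeta_\sigma\rangle+dv_\sigma .
\end{equation}

\begin{prop}\label{prop:charts}
The coordinates $(\xi,\zeta_\sigma)$ give the following identifications.
\begin{itemize}
\item[(a)] If $\sigma$ is a chamber or a matter facet, then $X_\sigma$ is an open subset of $\cX_0$.
\item[(b)] If $\sigma$ is a root facet in $\ker\alpha_j$, then the degeneration of $(L,0)$ is an open subset of the restriction of $\cX$ to the $\tau_j$-axis.
\end{itemize}
\end{prop}

\begin{proof}
Choose a rational point $a\in\sigma$, an integral $\mu_0=(ka,k)$, and $b\in\cB$ of degree $\mu_0$ with leading term $e_{\mu_0}\zeta^{\mu_0}$. The open set is $\{b\ne0\}$. Its ring of functions depends only on the pieces of degree $\mu=(\lambda,0)+N\mu_0$ with $N\gg0$. On such $\mu$, every root and every $\ell_i$ that is nonzero on $\sigma$ has the same sign as on $\sigma$. Part (a) now follows from the formula for $\cB/(\tau)$.

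For (b), write $\alpha=\alpha_j$. Restriction to the axis truncates $f=\sum c_\nu z^\nu\in\cA_{\le\mu}$ to the exponents $\nu$ between $\mu$ and $s_\alpha\mu$. We claim that the truncation, written in $\zeta_\sigma$, lies in $\cA(L,0)$. It is $s_\alpha$-invariant, and $\cA(L,0)$ is free over $\bC[\ft]^{s_\alpha}$. So it suffices to check this at a general point $p$ of each linear wall.

Suppose that the wall is not $\ker\alpha$, and let $M=Z_G(p)$. Each retained $\nu$ is maximal among the exponents of $f$ for the dominance order of $M$. By (A2), and (A1) for $M$, the quotient $c_\nu/e_\nu$ is regular at $p$. This is the required condition.

If the wall is $\ker\alpha$, the truncation is a $\pi_1(L)$-homogeneous component of $f$. By (A2) it lies in the localization of $\cA(L,\bN)\subset\cA(L,0)$. The factors in \eqref{eq:twist} are units at $p$, since $\chi_i\parallel\alpha$ implies $\ell_i|_\sigma=m_i>0$. They are permuted by $s_\alpha$, so $\zeta_\sigma^{\alpha^\vee}=\zeta^{\alpha^\vee}$ on $\ker\alpha$. By (A4), the substitution \eqref{eq:twist} preserves the localization of $\cA(L,0)$. This proves the claim.

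By (A1), the two graded pieces of degree $\mu$ have the same leading terms at each $\mu-d\alpha^\vee$. Hence they are equal.
\end{proof}

\begin{remark}[Extension principle]\label{rem:ext}
By flatness, $\cX\to\bC^r$ is smooth at each smooth point $x$ of $X_\sigma$. If $\xi(x)\in\ft^\circ$, then $(\xi,\zeta,\tau)$ are local coordinates on $\cX$ at $x$. In general, each divisor $\{\tau_j=0\}$ through $x$ is smooth and contains such points. So a meromorphic function or tensor near $x$ is regular, provided that it is regular where $\tau_1\cdots\tau_r\ne0$ and regular in the coordinates $(\xi,\zeta,\tau)$. In particular, $\Omega=d\theta$ is a relative symplectic form near $x$.
\end{remark}

\begin{lemma}\label{lem:simple}
Each nonzero $\chi_i$ is primitive, and the hyperplanes $\{\ell_i=0\}$ are pairwise distinct. Hence $X_\sigma=T^*\bC\times T^*(\bC^\times)^{n-1}$ for every matter facet $\sigma$.
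\end{lemma}

\begin{proof}
Each such hyperplane has a $W$-translate that contains a matter facet $\sigma$. Let $\xi_1$ be a primitive character constant on $\sigma$, and put $k=\sum_{\ell_i|_\sigma=0}|\chi_i/\xi_1|$. Then $X_\sigma=\{xy=\xi_1^k\}\times T^*(\bC^\times)^{n-1}$. We must show that $k=1$.

Suppose that $k\ge2$. Extend local coordinates $\eta$ on the second factor to $\cX$, near a singular point. By versality, $\cX$ has a local equation $xy=P(\xi_1;\eta,\tau)$, with $P$ monic of degree $k$ in $\xi_1$. On the surfaces where $(\eta,\tau)$ is constant, $\Omega=\gamma\,d\xi_1\wedge dx/x$. The function $\gamma$ is holomorphic by Remark \ref{rem:ext} and normality. It has no zero on the punctured central surface, so $\gamma(0)\ne0$.

Since $X$ is smooth, the general surface is smooth, and $P$ has distinct roots. The vanishing sphere over the segment joining two closest roots $\xi',\xi''$ has period $\pm2\pi i(\gamma(0)+o(1))(\xi'-\xi'')\ne0$. This contradicts $\Omega=d\theta$.
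\end{proof}

\section{Liouville sector structures on $X$}\label{sec:sector}

We equip $X$ with the Liouville form $\vartheta=\re\theta$. Gradings come from the holomorphic symplectic structure, and Lagrangians carry spin structures. Let $h$ be a smooth positive function on $\fc\setminus0$, homogeneous of degree one. We identify $\partial_\infty X$ with $\{h\circ\pi=1\}$. Let $H$ be a smooth positive function on $\fc$, equal to $1$ near $0$ and to $h$ where $h\ge2$.

\subsection{Exhaustion by sectors}

Recall that a Liouville sector is an exact symplectic manifold with boundary, cylindrical at infinity, which has a function $I$ that is linear at infinity and whose Hamiltonian field points outward along the boundary \cite[Definition 2.4]{GPS1}.

\begin{prop}\label{prop:sector}
There is a smooth increasing family of Liouville sectors $X_C\subset X$, for $C\gg0$, each proper over $\fc$. Every subset of $X$ that is proper over $\fc$ and cylindrical at infinity lies in some $X_C$. The same holds for $X\times\bC$, with the radial Liouville form on $\bC$, over $\fc\times\bC$.
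\end{prop}

\begin{proof}
Put $\|\lambda\|=\sum_\beta|\beta(\lambda)|$, where $\beta$ runs over a finite $W$-stable spanning set of characters containing the roots and the $\chi_i$. On dominant coweights this norm is strictly increasing for the dominance order. Its domains of linearity cut the dominant cone into pointed cones. Let $E$ be the set of primitive generators of their rays.

Filter $\cA_0$ by the norms of the exponents, and let $\cR$ be the Rees algebra, with parameter $\epsilon$. By (A1), $\cR/\epsilon=\bigoplus\bC[\ft]^{W_\lambda}e_\lambda z^\lambda$. The product and bracket of two terms are the usual ones if their exponents lie in a common cone, and are zero otherwise.

For $\lambda\in E$, choose $r_\lambda\in\cA_{\le\lambda}$ with leading term $e_\lambda z^\lambda$, homogeneous of some degree $d_\lambda$. Put $\hat r_\lambda=\epsilon^{\|\lambda\|}r_\lambda$. Then $\cR/\epsilon$ is finite over $\bC[\fc][\hat r_\lambda]$. By the graded Nakayama lemma, the map
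\begin{equation}\label{eq:finite}
(\epsilon,\pi,\hat r):\Spec\cR\longrightarrow\bC\times\fc\times\bC^E
\end{equation}
is finite.

Put $P_\lambda=\{\frac12(\xi,\xi),\log r_\lambda\}$, with the sign convention $\{f,\log z^\lambda\}=\partial_\lambda f$. At a point with $\epsilon=0$, the $\lambda$ with $\hat r_\lambda\ne0$ lie in a common cone. For such $\lambda,\lambda'$ and for $f\in\bC[\fc]$, the leading terms give
\begin{equation}\label{eq:brackets}
\begin{gathered}
\{\log r_\lambda,\log r_{\lambda'}\}=0,\qquad\{P_\lambda,\log r_{\lambda'}\}=(\lambda,\lambda'),\\
\{P_\lambda,f\}=0,\qquad\{f,\log r_\lambda\}=\partial_\lambda f .
\end{gathered}
\end{equation}
The function $\partial_\lambda f$ is integral over $\bC[\fc]$, so it is bounded over compact subsets of $\fc$.

Choose a smooth convex function $b$ on $\bR$ that vanishes exactly on $(-\infty,0]$, with $b(1)=1$. For $D>0$, set
\[
x_\lambda=\log|r_\lambda|-d_\lambda\log H-C\|\lambda\|,\qquad
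\varphi=\sum_{\lambda\in E}b(x_\lambda/D),\qquad
I=\sum_{\lambda\in E}b'(x_\lambda/D)\re P_\lambda .
\]
Let $X_C=\{\varphi\le1\}$. It is proper over $\fc$ by \eqref{eq:finite}. Where $h\ge2$, the function $\varphi$ is invariant under the Liouville flow and $I$ is linear. The exhaustion property follows. It remains to show that $\{I,\varphi\}>0$ on $\{\varphi=1,\ h\le2\}$, for then $I$ or $-I$ is the required function.

Write $b'_\lambda=b'(x_\lambda/D)$, and similarly $b''_\lambda$. For the real bracket we have
\[
D\{I,\varphi\}=\sum_{\lambda,\lambda'}b'_\lambda b'_{\lambda'}\{\re P_\lambda,x_{\lambda'}\}
+\frac1D\sum_{\lambda,\lambda'}b''_\lambda b'_{\lambda'}\re P_\lambda\,\{x_\lambda,x_{\lambda'}\}.
\]
Fix $D$, and regard our points as points of $\Spec\cR$ with $\epsilon=e^{-C}$. By \eqref{eq:finite} they stay in a compact set. In the terms that contribute, $|\hat r_\lambda|$ and $|\hat r_{\lambda'}|$ are bounded below. So \eqref{eq:brackets} shows that, as $C\to\infty$,
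\[
D\{I,\varphi\}=\Big|\sum_\lambda b'_\lambda\lambda\Big|^2+O(1/D)+o(1),
\]
where the constant in $O(1/D)$ is independent of $D$. For large $C$ the contributing $\lambda$ lie in one pointed cone, and some $b'_\lambda\ge1/|E|$. So the first term has a positive lower bound independent of $D$. Choose $D$ large, and then $C$ large.

For $X\times\bC$, take $H$ to be a smooth positive function on $\fc\times\bC$, homogeneous of degree one outside a compact set. The functions $r_\lambda$ and $P_\lambda$ do not depend on the new factor, so the same calculation applies.
\end{proof}

The inclusions $X_C\subset X_{C'}$ are deformations, so they induce equivalences \cite{GPS1}. This defines $\cW(X)$. It is also the colimit over all subsectors proper over $\fc$, so it depends on no choices. For $\bN=0$ it is the category of \cite[Remark 4.2]{Jin}.

\subsection{Functors from the charts}\label{ss:functors}

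Let $\sigma$ be a chamber or a facet. We construct a functor
\[
\iota_\sigma:\cW(X_\sigma)\longrightarrow\cW(X)
\]
by embedding a sector $P=(X_\sigma)_C$ into $X$, in two steps.

First, the Liouville form of $X_\sigma$ and the restriction of $\vartheta$ differ by $d\re v_\sigma$, by \eqref{eq:theta}. The time-one flow of $\pm\re v_\sigma\cdot\log H$ identifies the two forms, up to the differential of a function with compact support over $\fc$. This flow translates the fibers of $\pi$, and is the identity near $\xi=0$.

Second, $X_\sigma$ lies in a fiber $\cX_{\tau_0}$. Here $\tau_0=0$, unless $\sigma$ is a root facet, in which case $\tau_0$ is a small nonzero point of the corresponding axis. The family is smooth along $X_\sigma$. For $\tau$ near $\tau_0$, the theorems of Moser and Gray move a large compact part of $P$ into $\cX_\tau$ by an exact embedding that preserves the Liouville form near its contact boundary. We extend this embedding by the Liouville flow. It converges smoothly to the inclusion as $\tau\to\tau_0$. Finally we take $\tau=\tau(g)$ and identify $\cX_\tau$ with $X$.

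For given $g$ the result is unique up to isotopy. The set of $g$ with $\tau(g)$ small is connected. Hence $\iota_\sigma$ is independent of $g$ when $\tau_0=0$. Moreover, if $\sigma'$ is a facet of a chamber $\sigma$, the embedding for $\sigma$ can be made in two stages, through $X_{\sigma'}$. Thus $\iota_\sigma$ is isomorphic to the composition
\begin{equation}\label{eq:trans}
\cW(T^*T^\vee)\longrightarrow\cW(X_{\sigma'})\xrightarrow{\ \iota_{\sigma'}\ }\cW(X),
\end{equation}
whose first arrow is the chamber functor of $X_{\sigma'}$.

We shall use three kinds of Lagrangians. Let $U\subset T^\vee$ be the maximal compact subgroup, so that $\bZ[\pi_1U]=S$.

\begin{itemize}
\item For a chamber $\sigma$, let $F_\sigma$ be the image under $\iota_\sigma$ of a cotangent fiber.
\item For a ring homomorphism $t:S\to\bk$, let $K_\sigma(t)$ be the image of the conormal bundle of $U$, with its $U$-invariant spin structure and the rank one local system $t$. It is an object of the category with coefficients in $\bk$.
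\item For a matter facet in $\{\ell=\chi+m=0\}$, choose coordinates $x,y$ on $T^*\bC$ with $xy=\chi(\xi)$, and $z_2,\dots,z_n$ on $(\bC^\times)^{n-1}$. The \emph{thimbles} are
\[
\Theta_\pm=\{y=\pm\bar x,\ z_2=\dots=z_n=1\}.
\]
They lie over $\{\pm\chi(\xi)\ge0\}$. They are conic after the Liouville form is changed by $-\frac12d\re\chi$, and we undo this change as in the first step above. Their images in $X$ are also written $\Theta_\pm$.
\end{itemize}

The cotangent fiber generates $\cW(T^*T^\vee)$ and has endomorphism algebra $S$ \cite{GPS3}. We normalize this identification so that $S$ acts through $t$ on the Floer cohomology with the conormal bundle. Then $S$ acts on $F_\sigma$, and up to shift
\begin{equation}\label{eq:koszul}
K_\sigma(t)\cong F_\sigma\otimes_S^{\mathbb L}\bk ,
\end{equation}
a finite Koszul complex. Take $\bk=S$ and $t=\mathrm{id}$. Then morphisms to or from $K_\sigma(\mathrm{id})$ compute, up to shift, morphisms to or from $F_\sigma$ together with their $S$-module structure.

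\subsection{Generation}

We adapt the proof of \cite[Theorem 1.13]{GPS2}. Let $w$ be the coordinate on $\bC$, and let $\ff\subset\partial_\infty(X\times\bC)$ be the boundary at infinity of $\Lambda\times\bR$. It consists of two copies of $\Lambda$. Define $\cW(X\times\bC,\ff)$ as the colimit of $\cW((X\times\bC)_C,\fu)$ over all $C$ and all closed neighborhoods $\fu$ of $\ff$.

Let $\gamma_c$, $c\in[-1,1]$, be a family of arcs in $\bC$ that starts at $i\bR$ and rotates the upper end past $-\infty$. Write $L\tilde\times\gamma_c$ for the cylindrized product of \cite{GPS2}, and put $\widetilde L=L\tilde\times i\bR$. Let $\cD$ be the quotient of $\cW(X\times\bC,\ff)$ by all the objects $L\tilde\times\gamma_1$.

\begin{lemma}\label{lem:descend}
Suppose that, in $\cD$, the object $\widetilde L$ is an iterated extension of shifts of $\widetilde L_1,\dots,\widetilde L_N$, or a direct sum of such shifts, or split-generated by them. Then the same relation holds between $L$ and the $L_k$ in $\cW(X)$.
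\end{lemma}

\begin{proof}
The relation involves finitely many objects and morphisms, so it holds at some stage $((X\times\bC)_C,\fu)$. Let $H'\ge|w|^2$ be a homogeneous smoothing of $\max(h,|w|^2)$, equal to $|w|^2$ near $\{h=0\}$. Choose $E$ so large that our Lagrangians are conic beyond $\{H'=E\}$. We also require that every point of $\{H'=E,\ h\le2\}$ in the sector has $|w|^2=E$, and lies in $\fu$ if $w$ is real.

The compact part $\{H'\le E\}$ of the sector lies in some $X_{C'}\times\bC$. Let $(\overline X,\ff')$ be the convex completion of a slightly larger sector. It contains $X_{C'}$ with its Liouville form, and $\cW(\overline X,\ff')\simeq\cW(X)$ \cite[\S1.1]{GPS2}.

Extend the inclusion of the compact part by the Liouville flow of $\overline X\times\bC$. A flow line starting at $\{H'=E\}$ never returns. Indeed, it is unchanged if $h\ge2$, and otherwise $|w|^2$ increases from $E$. It can tend to the product stop only if it starts in $\fu$. So we obtain an inclusion of stopped sectors
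\[
((X\times\bC)_C,\fu)\longrightarrow(\overline X,\ff')\times(\bC,\{\pm\infty\})
\]
that preserves our cylindrized products. In the target, $L\mapsto\widetilde L$ is fully faithful by the K\"unneth embedding \cite[Theorem 1.5]{GPS2}. Also $L\tilde\times\gamma_1=0$ there, since $\gamma_1=0$ in $\cW(\bC,\{\pm\infty\})$.
\end{proof}

After a perturbation, any $L$ meets $\Lambda$ transversely at finitely many smooth points $p_1,\dots,p_N$. Near the stop, $\partial_\infty(L\tilde\times\gamma_c)$ is a Reeb translate of the Legendrian lift of $L$ to $X\times\bR$. So it crosses $\ff$ once at each $p_k$. The crossings occur in the order of the values at the $p_k$ of a primitive of $\vartheta|_L$. After composing with a flow supported away from $\ff$, we may assume that the isotopy is positive. By the wrapping exact triangle \cite[Theorem 1.10]{GPS2}, the continuation map at the crossing $p_k$ has as its cone the linking disc $D_{p_k}$. Hence
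\begin{equation}\label{eq:ext}
\widetilde L\text{ is an iterated extension of }D_{p_1},\dots,D_{p_N}\text{ in }\cD .
\end{equation}
Up to shift, $D_p$ depends only on the irreducible component of $\Lambda$ that contains $p$.

Let $\sigma$ be a chamber, and let $o\in X_\sigma$ be the point $\xi=0$, $\zeta_\sigma=1$. Extend $(\xi,\log\zeta_\sigma)$ to relative holomorphic Darboux coordinates on $\cX$ near $o$. Let $\Delta_\tau\subset\cX_\tau$ be the small holomorphic Lagrangian disc on which the last $n$ coordinates vanish.

\begin{prop}\label{prop:split}
Let $\tau=\tau(g)$ be small, and let $\Delta$ be a general small holomorphic Lagrangian perturbation of $\Delta_\tau$. Then $\widetilde F_\sigma\cong\bigoplus_{p\in\Delta\cap\Lambda}D_p$ in $\cD$, for suitable gradings of the $D_p$.
\end{prop}

\begin{proof}
\emph{Step 1. A half turn.} By Sard's theorem, $\Delta$ meets $\Lambda$ transversely at smooth points $p_1,\dots,p_N$, all close to its center. Let $s_k\in\bC$ be the value at $p_k$ of a holomorphic primitive of $\theta|_\Delta$. A holomorphic Hamiltonian can take arbitrary values at the $p_k$, and so moves the $s_k$ independently. We may therefore assume that the $s_k$ have distinct real parts and that no three are collinear.

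The $\bC^\times$-action preserves $\Lambda$ and permutes the cotangent fibers of $X_\sigma$. So for $0\le\phi\le\pi$, the disc $e^{i\phi}\cdot\Delta$ is close to a disc in a cotangent fiber. By small Hamiltonian perturbations of the images of these fibers, we obtain a family of representatives $F^\phi$ of $F_\sigma$ that agree with $e^{i\phi}\cdot\Delta$ near $\Lambda$.

After reparametrizing $c$, the Lagrangian $F^\phi\tilde\times\gamma_c$ meets the stop exactly along the curves $c=\re(e^{i\phi}s_k)$. We call these curves \emph{wires}. Any two wires cross exactly once. Label a complementary region by the set $I$ of wires above it. It defines an object $E_I$, with $E_\emptyset=0$ and $E_{\{1,\dots,N\}}=\widetilde F_\sigma$. Across wire $k$ there is a continuation map $E_I\to E_{I\cup k}$ with cone $D_{p_k}$.

\emph{Step 2. The square at a crossing is a pushout.} At a crossing of wires $j$ and $k$, the Legendrian boundary $\Gamma$ meets $\ff$ at two points. Choose disjoint balls $B_j,B_k\subset\Gamma$ around them. Take a neighborhood
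\[
O=\{(x,\eta,z)\in J^1\Gamma:\ |\eta|<\epsilon,\ |z|<\delta\},\qquad\delta\ll\epsilon,
\]
that meets $\ff$ only over these balls, and enlarge the stop to $\ff\cup O^c$. The four objects around the crossing and their continuation maps are defined for this larger stop. The square commutes, since the two positive isotopies around it are homotopic through positive isotopies.

Consider a contact Hamiltonian $\beta_1(|\eta|)\beta_2(z)$ that is positive exactly on $O$, with $\beta_1$ nonincreasing and constant on $[0,\epsilon/2]$. Its flow satisfies $\dot z\ge\frac\epsilon2|\dot x|$. So no trajectory travels from one ball to the other. This stays true after we cut the Hamiltonian off along $\ff$, over the two balls. The resulting flow is a complete Reeb flow on $O\setminus\ff$, and so is cofinal \cite[\S2.1]{GPS2}. Hence $\Hom(D_{p_j},D_{p_k})=0$ for the larger stop.

The total cofiber of the square is built from copies of $D_{p_j}$, and also from copies of $D_{p_k}$. It therefore has no endomorphisms, and vanishes. So the square is a pushout, and it remains one in $\cD$.

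\emph{Step 3. Splitting.} Apply a cohomological functor to obtain graded groups $M_I$. We have $M_\emptyset=0$, and a Mayer--Vietoris sequence at each crossing. We claim that in any diagram with these properties, all maps $M_I\to M_{I\cup j}$ are injective.

We use induction on $N$. Let $k$ be the top wire at $\phi=0$. It descends through all the others. Following it, the Mayer--Vietoris sequences show in turn that
\[
M_{\{k\}}\oplus M_I\xrightarrow{\ \sim\ }M_{I\cup k}
\]
for each region $I$ just above it. In particular, $M_{\{k\}}$ injects into $M_{\{1,\dots,N\}}$. This map factors through $M_I$ for every region with $k\in I$, because all squares commute. Replace each such $M_I$ by $M_I/M_{\{k\}}$. The Mayer--Vietoris sequences stay exact, and the maps across wire $k$ become isomorphisms. So we can erase that wire and apply the inductive hypothesis. The claim follows.

Taking the functor $\Hom^*(D_{p_j},-)$, we see that the connecting map of each triangle $E_I\to E_{I\cup j}\to D_{p_j}$ is zero. So all these triangles split.
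\end{proof}

\begin{lemma}\label{lem:meet}
Each irreducible component of $\Lambda$ meets $\Delta_{\tau(g)}$ for some chamber $\sigma$ and some $g$ with $\tau(g)$ arbitrarily small.
\end{lemma}

\begin{proof}
The group $Z=\ker\tau$ acts on $X$, and changing $g$ by $Z$ translates the disc. So it suffices to treat a $Z$-orbit of components. Let $\mathfrak a\subset\cA$ be its radical homogeneous ideal, and put
\[
\cB'=\bigoplus_\mu g^{-\mu}\cA_{\le\mu}/(\mathfrak a\cap\cA_{\le\mu}).
\]
This ring has no $\tau$-torsion, so it has pure dimension $n+1+r$. The quotient $\cB'/(\tau)$ is nonzero, since its part of degree $\mu=0$ is $\bC$. Hence it has a multigraded quotient domain $Q$ of dimension at least $n+1$.

If $f(0)=0$, then $fe_\mu\zeta^\mu$ is nilpotent modulo the ideal of $0\in\fc$, so it vanishes in $Q$. Thus the graded pieces of $Q$ have dimension at most one, and its monoid of degrees has rank $n+1$. This monoid therefore contains some $(ka,k)$ with $k>0$ and $a$ in a chamber $\sigma$. So $\Proj\cB'$ meets $X_\sigma$, necessarily in $\{\xi=0\}$. Being $T^\vee$-invariant, it contains $o$.

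The variety $\Proj\cB'$ has pure dimension $n+r$, and $\bigcup_\tau\Delta_\tau$ is cut out by $n$ equations. Their intersection has dimension at least $r$ at $o$, and $o$ is isolated in its fiber over $\tau=0$. So it maps onto a neighborhood of $0\in\bC^r$.
\end{proof}

Isolated intersections of complex subvarieties of complementary dimension persist under holomorphic perturbation. So by Proposition \ref{prop:split}, each linking disc in \eqref{eq:ext} is, up to shift, a summand of some $\widetilde F_\sigma$. Lemma \ref{lem:descend} now gives the following.

\begin{cor}\label{cor:gen}
The objects $F_\sigma$ split-generate $\cW(X)$.
\end{cor}

\section{The wrapping Hamiltonians and wrapped Floer cochains}\label{sec:wrap}

\subsection{Choices of wrapping Hamiltonians}

The flow of $h\circ\pi$ is a complete Reeb flow on $\partial_\infty X$. So it gives cofinal wrappings for every choice of $h$ \cite[\S2.1]{GPS2}. We make a choice similar to one in \cite[\S6.2]{Jin}. A \emph{flat} is an intersection of linear walls, with $\ft$ itself included. Let $\fz(p)$ be the smallest flat containing $p$.

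\begin{lemma}\label{lem:h}
We may choose $h$, viewed as a $W$-invariant function on $\ft$, with the following properties.
\begin{itemize}
\item[(a)] Near each $p\ne0$, it depends only on the orthogonal projection to $\fz(p)$.
\item[(b)] It is arbitrarily $C^1$-close to $|\xi|$ on the unit sphere, and equals $|\xi|$ outside an arbitrarily small conic neighborhood of the linear walls.
\end{itemize}
\end{lemma}

\begin{proof}
Take $0=\epsilon_0\ll\epsilon_1\ll\dots\ll\epsilon_n\ll1$. Let $\log h$ be a symmetric regularized maximum, of width much less than $\epsilon_1$, of the functions $\log|\pr_\fz\xi|+\epsilon_{\operatorname{codim}\fz}$, where $\fz$ runs over the nonzero flats.

A flat $\fz$ that contributes at $p$ makes an angle $O(\sqrt{\epsilon_{\operatorname{codim}\fz}})$ with $p$. This gives (b). Suppose that some linear wall contained $p$ but not $\fz$. Its intersection with $\fz$ would satisfy the same angle bound, and would give a much larger term. So every contributing flat lies in $\fz(p)$, which gives (a). The stabilizer of $p$ fixes $\fz(p)$ pointwise, so (a) also shows that $h$ is smooth on $\fc\setminus0$.
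\end{proof}

\subsection{The calculation of wrapped Floer cochains}

\begin{prop}\label{prop:chords}
Let $\sigma,\sigma'$ be chambers. In (i) and (iii), let $S$ act through $F_\sigma$.
\begin{itemize}
\item[(i)] $\Hom(F_{\sigma'},F_\sigma)$ is quasi-isomorphic to a complex of free $S$-modules of total rank $|W|$.
\item[(ii)] Over a field, $\Hom(K_{\sigma'}(t'),K_\sigma(t))$ vanishes if $t'\notin Wt$. It is nonzero if $t'=w(t)$ for exactly one $w\in W$.
\item[(iii)] Let $\Theta_\pm$ be the thimbles of a matter facet in $\{\ell=\chi+m=0\}$. There is a spectral sequence of $S$-modules converging to $H^*\Hom(\Theta_\pm,F_\sigma)$ whose first page, ignoring degrees, is
\[
\bigoplus_{w:\ \pm\ell|_{w\sigma}>0}S/(1+e^{w^{-1}\chi}).
\]
The same holds for $\Hom(F_\sigma,\Theta_\pm)$, with the inequality reversed.
\end{itemize}
\end{prop}

\begin{proof}
By \eqref{eq:koszul}, each case concerns the morphisms between $K=K_\sigma(t)$ and a Lagrangian $L$ of one of our three kinds. The chart of $L$ belongs to a chamber or a matter facet. We treat chords from $L$ to $K$. For the other direction, the momenta below change sign.

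Choose a rational point $a$ in the face of $L$, and a rational point $a'\in\sigma$, so that each $wa'-a$ is nonzero and lies in $\ft^\circ$. Put $p_w=(wa'-a)/|wa'-a|$. Choose $h$ as in Lemma \ref{lem:h}, so that $h=|\xi|$ near each $p_w$, and so that $\nabla h(p)$ is a positive multiple of $p_w$ only for $p\in\bR_{>0}p_w$. Embed the two charts using
\[
g=\exp(\kappa a),\qquad g'=\exp(\kappa a'),\qquad\kappa\gg0 .
\]

Let $U_L\subset U$ be trivial for a fiber, the circle with cocharacter $\chi$ for a thimble, and all of $U$ for a conormal. Locally over $\ft^\circ$, the model of $L$ in $\cX_0$ has the form
\begin{equation}\label{eq:model}
\{\operatorname{Im}\xi\perp\mathrm{Lie}\,U_L,\quad\zeta\in U_L\cdot\gamma(\xi)\},
\end{equation}
with $\gamma$ smooth. The same applies to $K$. In the coordinates $(\xi,\zeta)$, neither $\vartheta$ nor $h$ depends on $\tau$. So, after a Legendrian isotopy that tends to zero with $\tau$, we may assume that $\partial_\infty L$ and $\partial_\infty K$ are exactly equal to their models over fixed neighborhoods of the $W$-orbits of the $p_w$.

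\emph{Step 1. Chords avoid the discriminant.} Consider chords from $x_\kappa\in\partial_\infty L$ to $x'_\kappa\in\partial_\infty K$, for a sequence $\kappa\to\infty$. After passing to a subsequence, the endpoints converge in $\cX$ to points $x,x'$ of the two charts. Put $p=\xi(x)$, $\fz=\fz(p)$ and $M=Z_G(p)$. Translate $a'$ and the coordinates of the second chart by an element of $W$. We can do this so that $\xi(x')=p$, and so that $a$ and $a'$ lie in the same Weyl chamber of $M$.

Suppose that $\fz\ne\ft$. By the choice of $a$ and $a'$, the vector $d=a-a'-\pr_\fz(a-a')$ is nonzero. For sufficiently divisible $k$, put
\[
\mu=(ka,k),\qquad\mu'=(ka',k),\qquad\nu=(k\pr_\fz(a-a'),0).
\]
Choose $f\in\cA(M,\bN)_{\le\mu}$ and $f'\in\cA(M,\bN)_{\le\mu'}$ whose leading coefficients are the generators given by (A1) for $M$. All roots and weights that vanish at $p$ also vanish on $\nu$. So $z^\nu$ is a unit in the localization of $\cA(M,\bN)$ at $p$. By (A2),
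\[
\Phi=z^\nu f'/f
\]
is a meromorphic function on $X$ near the fiber over $p$. The exponents of its numerator and denominator have the same projection to $\fz$. So $\Phi$ is invariant under the flows of functions of $\pr_\fz\xi$. By Lemma \ref{lem:h}(a), it is constant along our chords.

Let $b\in\cB$ be an element of degree $\mu$ defining the first chart. The functions $g^{-\mu}f/b$, $g^{-\mu'}f'/b$ and $g^{-\nu}z^\nu$ are regular at $x$, by Remark \ref{rem:ext}. On $\cX_0$ the first is a product of roots that do not vanish at $p$, so it is nonzero at $x$. Hence $g^{\mu-\mu'-\nu}\Phi$ is regular at $x$. The same argument applies to $\Phi^{-1}$ at $x'$. Since $\mu-\mu'-\nu=(kd,0)$, we obtain
\[
|\Phi(x_\kappa)|=O(e^{-\kappa k(a,d)}),\qquad|\Phi(x'_\kappa)^{-1}|=O(e^{\kappa k(a',d)}).
\]
Multiplying gives $1=O(e^{-\kappa k|d|^2})$, which is absurd. So $p\in\ft^\circ$.

The same argument applies to intersection points of $L$ and $K$, viewed as chords of length zero.

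\emph{Step 2. The chords over $\ft^\circ$.} Return to the original $a'$. Over $\ft^\circ$ we have $X=(\ft^\circ\times T^\vee)/W$. In time $s$, the flow translates $\log|z|$ by $s\nabla h$, where the gradient is taken in $\re\xi$. The $\zeta$-coordinates of the endpoints are bounded. So for some $w\in W$,
\begin{equation}\label{eq:chord}
s\nabla h(\xi)=\kappa(wa'-a)+O(1).
\end{equation}
This excludes $s=0$, so $L\cap K=\emptyset$. The limit $p$ is real, because the model of $K$ lies over $\ft_\bR$. Hence $p=p_w$.

Thus for large $\kappa$, all chords end where the Legendrians are given by \eqref{eq:model}. There $\xi$ is real, and the error term in \eqref{eq:chord} is a fixed smooth function of $\xi$. By the implicit function theorem, there is one nondegenerate solution $(s,\xi)$ with $|\xi|=1$ for each $w$. There is no condition on the argument of $z$, since $K$ is $U$-invariant. So the chords for $w$ form one Morse--Bott $U_L$-orbit, provided that $L$ lies over $p_w$. This always holds for a fiber or a conormal. For $\Theta_\pm$ it means $\pm\chi(wa'-a)=\pm\ell(wa')>0$.

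\emph{Step 3. Floer cohomology.} Wrap $L$ past the last chord. Further wrapping does not change the Floer cohomology, and the intersection with $K$ is now clean along the orbits just found. For a fiber, these are $|W|$ transverse points, which proves (i).

In general, the action filtration gives a spectral sequence starting from the local Floer cohomologies \cite{Poz,Sch}. Near each orbit, $U_L$ acts freely and preserves both Lagrangians. The local model is therefore the pair $U_L\times\bR^j$, $U_L\times i\bR^j$ in $T^*U_L\times\bC^j$. For invariant spin structures, its Floer cohomology is, up to shift, the cohomology of $U_L$ with coefficients in the ratio of the two local systems. This proves (ii).

The spin structure of a thimble is not invariant, since a full rotation of a plane does not lift to a loop in the spin group. It differs from the invariant one by the sign local system on the circle. In the coordinates of $K$, this circle has class $w^{-1}\chi$. So for $t=\mathrm{id}$ the local cohomology is $S/(1+e^{w^{-1}\chi})$. This proves (iii).
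\end{proof}

\section{Homological mirror symmetry}\label{sec:hms}

\begin{thm}\label{thm:main}
For suitable gradings of the $F_\sigma$, the algebra $\bigoplus_{\sigma,\sigma'}H^*\Hom(F_\sigma,F_{\sigma'})$ is concentrated in degree zero and is isomorphic to $A$. Hence $\cW(X)\simeq\Perf(A)$.
\end{thm}

The last assertion follows from the first and Corollary \ref{cor:gen}, since an $A_\infty$-algebra with cohomology in degree zero is formal.

\subsection{The algebra $A$}

Write $\doteq$ for equality up to a unit of $S$. For a simple root $\alpha$, let $\partial_\alpha=(1-e^\alpha)^{-1}(1-s_\alpha)$, an operator on $S$. Together with $S$, these generate the Demazure algebra $\cH=\bigoplus_wS\partial_w$. If $[G,G]$ is simply connected, then $\cH=\End_R(S)$; see \cite[\S1]{HLS}.

The algebra $A$ acts by convolution on $\bigoplus_\sigma K^{G\times\bC^\times}(Y_\sigma)|_{q=-1}=\bigoplus_\sigma S$. We let $S$ act on $A(\sigma,\sigma')$ through the target $\sigma'$. Besides the elements of $S$, we have the following operators in $A$.

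\begin{itemize}
\item Let $\sigma_\pm$ be the two chambers at a matter facet in $\{\ell=\chi+m=0\}$, with $\pm\ell>0$ on $\sigma_\pm$. Then $Y_{\sigma_-}$ is a divisor in $Y_{\sigma_+}$, by Lemma \ref{lem:simple}. Restriction gives $u\in A(\sigma_+,\sigma_-)$, acting by $1$. Pushforward gives $v\in A(\sigma_-,\sigma_+)$, acting by a unit times $1+e^\chi$.
\item If $\sigma$ has a root facet in $\ker\alpha$, then $\bN_\sigma$ is stable under the minimal parabolic of $\alpha$. Push and pull along the resulting $\mathbb P^1$-bundle show that $\partial_\alpha\in A(\sigma,\sigma)$.
\end{itemize}

The next lemma is the $K$-theoretic form of a standard argument \cite{CG,Sau,Web1}.

\begin{lemma}\label{lem:A}
The action of $A$ is faithful, and the operators above generate $A$. Each $A(\sigma,\sigma')$ is free of rank $|W|$ over $S$. The precomposition maps $u^*$ and $v^*$ between $A(\sigma_-,\sigma')$ and $A(\sigma_+,\sigma')$ satisfy
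\begin{equation}\label{eq:det}
\det u^*\doteq\prod_{\ell|_{w\sigma'}>0}(1+e^{w^{-1}\chi}),\qquad
\det v^*\doteq\prod_{\ell|_{w\sigma'}<0}(1+e^{w^{-1}\chi}).
\end{equation}
\end{lemma}

\begin{proof}
Relative position of flags stratifies $Y_{\sigma'}\times_\bN Y_\sigma$ by the varieties
\[
Z_w=G\times^{B\cap wBw^{-1}}(\bN_{\sigma'}\cap w\bN_\sigma).
\]
The classes of their closures span $A(\sigma,\sigma')$ over $S$. By localization, the class of $\overline Z_w$ acts as $c_ww$ plus terms lower in the Bruhat order, where
\[
c_w\doteq\prod_{\ell_i|_{\sigma'}>0>\ell_i|_{w\sigma}}(1+e^{\chi_i})\prod_{\alpha>0>w^{-1}\alpha}(1-e^\alpha)^{-1}.
\]
Since $c_w\ne0$, these operators are linearly independent. This gives freeness and faithfulness. The maps $u^*$ and $v^*$ are triangular in these bases, and comparing the $c_w$ gives \eqref{eq:det}.

Take a general segment from $w\sigma$ to $\sigma'$ and fold it into the dominant cone. Compose the operators attached to the facets that it meets. The segment crosses each hyperplane at most once. So the reflections form a reduced word for $w$, and the product has leading term $c_ww$ up to a unit. These products therefore form a basis.
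\end{proof}

\subsection{Statement of main propositions}

\begin{prop}[Pure gauge theory]\label{prop:pure}
Let $\bN=0$, and write $F$ for the disc of the only chamber. Then $H^*\Hom(\Sigma,F)$ is free of rank one over $S$. The algebra $H^*\End(F)$ acts faithfully on it, with image $\cH$.
\end{prop}

\begin{prop}[One matter field]\label{prop:matter}
Let $G=T$, and let $\bN$ be a primitive character $\chi$. Write $F_\pm$ for the discs of the two chambers. There are homogeneous morphisms $u:F_+\to F_-$ and $v:F_-\to F_+$ that commute with $S$ and satisfy $vu\doteq1+e^\chi$. Up to shift, their cones are $\Theta_+$ and $\Theta_-$ respectively.
\end{prop}

We now deduce the theorem from these two propositions.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $E(\sigma,\sigma')=H^*\Hom(F_\sigma,F_{\sigma'})$ and $V(\sigma)=H^*\Hom(\Sigma,F_\sigma)$. Let $\rho$ be the action of $E=\bigoplus E(\sigma,\sigma')$ on $\bigoplus V(\sigma)$.

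\emph{Step 1. The representation.} Let $\sigma_0$ be the chamber on which all $\ell_i$ are positive. The functor $\cW(J)\to\cW(X)$ is fully faithful, because the flow of $h$ preserves $J$ and is cofinal for both categories. It sends $F$ to $F_{\sigma_0}$, since the degeneration of $J$ is $\{z_0\ne0\}\subset\cX$. So by Proposition \ref{prop:pure}, $V(\sigma_0)\cong S$ and $\rho E(\sigma_0,\sigma_0)=\cH$.

At each matter facet, Proposition \ref{prop:matter} and \eqref{eq:trans} give morphisms $u,v$ between $F_{\sigma_\pm}$. The function $\ell$ is positive on every $w\sigma_0$. So $\Hom(F_{\sigma_0},\Theta_+)=0$, by Proposition \ref{prop:chords}(iii). By Corollary \ref{cor:gen} for $J$, also $\Hom(\Sigma,\Theta_+)=0$. Thus $u$ induces isomorphisms on $E(\sigma_0,-)$ and on $V$.

Any two chambers are joined by crossing matter facets. So every $V(\sigma)$ is free of rank one over $S$. Grade $F_\sigma$ so that $V(\sigma)$ lies in degree zero, and choose a generator. Then $u$ acts by a unit, $v$ acts by a unit times $1+e^\chi$, and
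\begin{equation}\label{eq:initial}
\rho E(\sigma_0,\sigma')=\cH\subset A(\sigma_0,\sigma')\qquad\text{for all }\sigma'.
\end{equation}

\emph{Step 2. The image contains $A$.} Suppose that $\sigma$ has a root facet in $\ker\alpha$. Proposition \ref{prop:pure} for its Levi subgroup, together with \eqref{eq:trans}, gives an action of $S+S\partial_\alpha$ on $V(\sigma)=S$ that extends multiplication. The element $s_\alpha$ must act as a unit times the usual $s_\alpha$. By the rule $\partial_\alpha f=\partial_\alpha(f)+s_\alpha(f)\partial_\alpha$, the element $\partial_\alpha$ acts as the usual $\partial_\alpha$ plus an element of $Ss_\alpha$. So the usual $\partial_\alpha$ lies in the image of $\rho$.

By Lemma \ref{lem:A}, the image of the degree zero part of $E$ now contains $A$. So the degree zero part of $E(\sigma,\sigma')$ has rank at least $|W|$ over $S$. The complex in Proposition \ref{prop:chords}(i) must therefore lie entirely in degree zero. Thus $E(\sigma,\sigma')$ is free of rank $|W|$, and $\rho$ is injective. We regard $A$ as a subalgebra of $E$.

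\emph{Step 3. Comparison of determinants.} Fix $\sigma'$, and let $d(\sigma)\in S\setminus0$ be the determinant of the inclusion $A(\sigma,\sigma')\subset E(\sigma,\sigma')$. At a matter facet, $u^*$ commutes with these inclusions, so
\[
d(\sigma_+)\,{\det}_A u^*\doteq d(\sigma_-)\,{\det}_E u^* .
\]
The cokernel of $u^*$ on $E(-,\sigma')$ is $H^*\Hom(\Theta_+,F_{\sigma'})$. Its length at each height one prime of $S$ is at most that of the first page in Proposition \ref{prop:chords}(iii). Since $S$ is factorial, \eqref{eq:det} shows that $\det_Eu^*$ divides $\det_Au^*$. So $d(\sigma_+)$ divides $d(\sigma_-)$.

The same argument with $v$ and $\Theta_-$ gives the reverse divisibility. Hence $d(\sigma)$ is independent of $\sigma$ up to units. By \eqref{eq:initial}, $d(\sigma_0)$ is a unit. Therefore $E=A$.
\end{proof}

\section{Proof of the main propositions}\label{sec:props}

\subsection{Proof of Proposition \ref{prop:matter}}

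Here $W$ is trivial. By Proposition \ref{prop:chords}(i), all four morphism spaces between $F_+$ and $F_-$ are free of rank one over $S$, acting through the target. In particular $H^*\End(F_\pm)=S$.

The action of $S$ through the source is given by a ring endomorphism $\beta$ of $S$. Let $t$ be the inclusion of $S$ in its fraction field. By \eqref{eq:koszul}, there is a nonzero morphism between the conormals with local systems $t\circ\beta$ and $t$. So $\beta=\mathrm{id}$, by Proposition \ref{prop:chords}(ii). Thus all morphisms commute with $S$.

The zero fiber $\Lambda$ has two components, on which $y=0$ and $x=0$ respectively. The discs $F_+$ and $F_-$ each meet $\Lambda$ once, transversely, in different components. The thimble $\Theta_+$ meets $\Lambda$ at a single point, where it is transverse to both components. So a small perturbation of it meets each component once. By \eqref{eq:ext} and Lemma \ref{lem:descend}, $\Theta_+$ is, up to shift, the cone of a homogeneous morphism $u$ between $F_+$ and $F_-$, in one direction or the other.

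By Proposition \ref{prop:chords}(iii),
\[
\Hom(\Theta_+,F_-)=0,\qquad H^*\Hom(\Theta_+,F_+)=S/(1+e^\chi).
\]
If $u$ went from $F_-$ to $F_+$, the first equation would make it split injective. Then $F_+$ would be a sum of two nonzero objects, which is impossible since $S$ has no nontrivial idempotents. So $u$ goes from $F_+$ to $F_-$, and the first equation says that it generates $H^*\Hom(F_+,F_-)$.

In the same way, $\Theta_-$ is the cone of a generator $v$ of $H^*\Hom(F_-,F_+)$. The second equation now reads $S/(vu)\cong S/(1+e^\chi)$. Hence $vu\doteq1+e^\chi$. \qed

\subsection{Proof of Proposition \ref{prop:pure} for simply connected $[G,G]$}

The map $J\to\fc$ is smooth. Its zero fiber is the centralizer of a regular nilpotent element of $G^\vee$. This is connected, because the center of $G^\vee$ is connected. The section $\Sigma$ meets it once. The disc $\Delta$ of Proposition \ref{prop:split} meets it $|W|$ times, since $\pi|_\Delta$ is a small perturbation of $\ft\to\fc$. By that proposition and Lemma \ref{lem:descend},
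\begin{equation}\label{eq:sum}
F\cong\bigoplus_{k=1}^{|W|}\Sigma[d_k]
\end{equation}
for some integers $d_k$.

Put $V=\Hom(\Sigma,F)$. By \eqref{eq:sum} and Proposition \ref{prop:chords}(i), $V$ is a perfect complex of $S$-modules whose fibers have total dimension at most one. It is nonzero, since $F\ne0$ by Proposition \ref{prop:chords}(ii). The Euler characteristic of the fibers is constant, so they all have dimension one. Thus $V$ is a shifted invertible module, and we may assume that $V=S$.

Let $R'=H^*\End(\Sigma)$. By \eqref{eq:sum}, $V$ is a sum of $|W|$ shifts of $R'$. So $R'$ lies in degree zero, all $d_k$ vanish, and $V$ is free of rank $|W|$ over $R'$. The action of $R'$ commutes with $S$, which identifies $R'$ with a subring of $S$. Moreover $H^*\End(F)=\End_{R'}(S)$.

It remains to show that $R'=R$. Let $t$ be the inclusion of $S$ in an algebraic closure $\bk$ of its fraction field. There are exactly $|W|$ homomorphisms $t':S\to\bk$ that agree with $t$ on $R'$. For each of them, $K(t')$ and $K(t)$ lie in the category generated by $\Sigma$. They correspond to the same one-dimensional $R'\otimes\bk$-module, so they are isomorphic and nonzero. By Proposition \ref{prop:chords}(ii), $t'\in Wt$.

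Hence all $|W|$ translates of $t$ agree on $R'$. So $R'\subset R$, and the two rings have the same fraction field. Since $S$ is free over $R'$, we get $R'=S\cap\operatorname{Frac}R'=R$. Therefore $H^*\End(F)=\End_R(S)=\cH$. \qed

\subsection{Proof of Proposition \ref{prop:pure} for reductive groups}

As in \cite[\S7]{Jin}, we use a finite covering. Choose an isogeny $G'\to G$ with $[G',G']$ simply connected, and mark its data with a prime. The map $J\to J'$ is a regular covering with group $\Gamma=X^*(T')/X^*(T)$, and it is compatible with the degenerations. The contractible Lagrangians $F$ and $\Sigma$ are lifts of $F'$ and $\Sigma'$.

Chords and holomorphic polygons lift to the covering. So the Floer complexes between $F'$ and $\Sigma'$ are graded by $\Gamma$, compatibly with products. Their neutral parts are the Floer complexes between $F$ and $\Sigma$. On $S'$ this is the evident grading, with neutral part $S$.

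Each graded piece of $S'$ contains a unit. So $V'=V\otimes_SS'$, where $V$ and $V'$ are the cohomologies of $\Hom(\Sigma,F)$ and $\Hom(\Sigma',F')$. Hence $V$ is invertible over $S$, and so is free of rank one. Use its generator to identify $V'$ with $S'$. Then $H^*\End(F)$ is the part of $\cH'=\bigoplus_wS'\partial_w$ that preserves the grading. The $\partial_w$ preserve it, because the roots lie in $X^*(T)$. So this part is $\bigoplus_wS\partial_w=\cH$. \qed

\end{document}
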